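\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}

\title[Weak conical K\"ahler-Einstein metrics along arrangements]{Weak Conical K\"ahler-Einstein Metrics Along Arrangements of Smooth Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the existence theorem for weak conical K\"ahler-Einstein metrics from one smooth hypersurface to unions of smooth hypersurfaces that are locally hyperplane arrangements, in every dimension and with no normal crossing assumption. The local model is explicit and is computed from Harder--Narasimhan filtrations of the arrangement. For angles outside finitely many hyperplanes, the K\"ahler-Einstein metric is quasi-isometric to the model, uniformly near all strata. For every choice of angles with finite volume, the comparison holds up to a power of a logarithm.
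\end{abstract}

\section{Introduction}

Let $X$ be a compact K\"ahler manifold and $D$ a smooth hypersurface. Yao \cite{Yao} constructed K\"ahler-Einstein metrics on $X\setminus D$ that are \emph{weak conical}, that is, quasi-isometric along $D$ to the flat cone of angle $2\pi\beta<2\pi$. Related and finer results are in \cite{Br,CGP,JMR}. Guenancia and P\u{a}un \cite{GP} treated simple normal crossing divisors. For an arbitrary divisor the metric is known to be conical on the normal crossing locus \cite{GP,Gu}, with constants that are not controlled near the remaining points.

This paper describes the metric at those points when $D=\bigcup D_i$ is an \emph{arrangement}. This means that the $D_i$ are smooth, and that each point has coordinates in which the $D_i$ through it are hyperplanes $H_i=\{\ell_i=0\}$, $i\in E$. Examples are hyperplane arrangements in $\mathbb P^n$, the diagonals in a power of a curve, and unions of abelian divisors. We assume $n=\dim X\ge2$ and fix weights $\gamma_i=1-\beta_i\in(0,1)$. For $S\subset E$ put $\gamma(S)=\sum_S\gamma_i$ and $\rk S=\dim\operatorname{span}\{\ell_i\}_{i\in S}$. A K\"ahler-Einstein metric with these angles can have finite volume only under the klt condition
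\begin{equation}\label{klt}
\gamma(S)<\rk S\qquad\text{for all }\emptyset\ne S\subset E,\text{ at every point.}
\end{equation}

Here is the local model. Arrange that $|\ell_i|<1$, take $x\notin D$, and put $a_i=-\log|\ell_i(x)|$. A \emph{flat} is a subset $G\subset E$ containing every $i$ for which $\ell_i$ lies in the span of $G$. At time $t\ge0$, give $i$ the weight $\gamma_i$ if $t<a_i$, and the weight $0$ otherwise. The \emph{slope} of a pair of flats $Q\subsetneq G$ is the weight of $G\setminus Q$ divided by $\rk G-\rk Q$. We define functions $b_i(t)$, starting from $b_i(0)=0$, as follows.
\begin{itemize}
\item The sets $\{i:b_i(t)\ge c\}$ form a chain of flats. In each step $Q\subsetneq G$, insert the largest flat $G'\subset G$ for which the slope of $Q\subsetneq G'$ is maximal, and continue with $G'\subset G$. The differences of consecutive flats in the refined chain are the \emph{blocks}.
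\item Each $b_i$ grows with speed equal to the slope of its block. The blocks are recomputed when two of them meet, and when $t$ reaches one of the $a_i$.
\end{itemize}
The process stops at $t=\max a_i$ after a bounded number of steps (Lemma \ref{flow}). With the final values $b_i=b_i(x)$, set
\begin{equation}\label{model}
\omega_*=\omega_{Euc}+\sum_{i\in E}e^{2b_i}\sqrt{-1}\,d\ell_i\wedge d\bar\ell_i,\qquad \cL=2+\max_i a_i .
\end{equation}
For independent forms $b_i=\gamma_ia_i$, and $\omega_*$ is the usual conical model. We call the weights \emph{generic} if $\gamma(S)/k\ne\gamma(S')/k'$ for all disjoint $S,S'\subset E$ with $S\neq\emptyset$ and all $1\le k,k'\le n$. This excludes finitely many hyperplanes in the space of weights.

\begin{thm}\label{main}
Let $D$ be an arrangement satisfying \eqref{klt}, and let $\omega_0$ be a K\"ahler form with $2\pi c_1(X)=\mu[\omega_0]+2\pi\sum\gamma_ic_1(D_i)$.
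\begin{enumerate}
\item[1.] If $\mu\le0$, or if $\mu>0$ and the twisted K-energy is proper, there is a current $\omega\in[\omega_0]$ with bounded potential solving $Ric(\omega)=\mu\omega+2\pi\sum\gamma_i[D_i]$.
\item[2.] For every such solution and every point of $X$ there are $C,N$ such that, on a neighborhood of the point minus $D$,
\[
C^{-1}\cL^{-N}\omega_*\le\omega\le C\cL^{N}\omega_* .
\]
\item[3.] If the weights at the point are generic, then $C^{-1}\omega_*\le\omega\le C\omega_*$.
\end{enumerate}
\end{thm}

Part 1 is known from pluripotential theory. The content of the theorem is in parts 2 and 3. When $D$ is smooth every weight is generic, and we recover the theorem of \cite{Yao}, with no positivity assumption on $D$.

Symmetric weights are usually not generic, but many are covered by a second statement. Call a nonempty flat $G$ \emph{irreducible} if it has no partition into two nonempty sets whose ranks add up to $\rk G$. Call it \emph{stable} if $\gamma(S)/\rk S<\gamma(G)/\rk G$ for all $\emptyset\neq S\subsetneq G$.

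\begin{thm}\label{stable}
Suppose that every irreducible flat at the point is stable. For $t<a_i$, let $G_i(t)$ be the irreducible component containing $i$ of the flat spanned by $\{j:a_j>t\}$. Then every solution $\omega$ is quasi-isometric to the metric \eqref{model} formed with
\[
b_i=\int_0^{a_i}\frac{\gamma(G_i(t))}{\rk G_i(t)}\,dt .
\]
\end{thm}

For example, along the diagonals $\{z_i=z_j\}\subset\C^n$ with a common weight $\gamma<2/n$,
\[
\omega\simeq\omega_{Euc}+\sum_{i<j}\ \prod_{l=1}^n\big(|z_l-z_i|+|z_l-z_j|\big)^{-\gamma}\,|d(z_i-z_j)|^2 .
\]

The closest earlier results are in dimension two. De Borbon and Spotti \cite{dBS} proved polynomial convergence to a flat cone at the stable multiple points of a Calabi-Yau line arrangement, and they point out that their argument breaks down in higher dimensions. De Borbon and Edwards \cite{dBE} constructed local Calabi-Yau metrics at unstable multiple points. Both papers give finer information than quasi-isometry. In higher dimensions, flat cones for special weights are studied in \cite{dBP}. Hein and Sun \cite{HS} found the asymptotics at certain isolated singularities of $X$, and \cite{Ka} develops a theory of tangent cones for conical limits. Fujita \cite{Fu} showed that K-stability of an arrangement is a slope condition, which suggests the shape of our model, although we do not use his theorem.

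We have no reference metric with controlled curvature, so we do not use a maximum principle against the model. Instead we follow the oscillation of linear functions on the balls of $\omega$ as the radius shrinks. A Bochner inequality, in the spirit of the Lichnerowicz obstruction of \cite{GMSY}, bounds the rate of decay. Harder--Narasimhan filtrations govern growth rates in a similar way for Hermitian-Yang-Mills connections \cite{ChS}.

Section 2 recalls the smoothing of the equation and the rough geometry that follows from it. Section 3 contains the estimates. Section 4 proves the theorems, and Section 5 says what is left open.

\section{Setting Up}

\subsection{The rough bound}
Let $S_i$ be a defining section of $D_i$. The equation for $\omega=\omega_0+\ddb\varphi$ is
\begin{equation}\label{MA}
\omega^n=e^{F-\mu\varphi}\prod|S_i|^{-2\gamma_i}\,\omega_0^n ,
\end{equation}
with $F$ smooth. By \eqref{klt} the density is in $L^p$ for some $p>1$. A bounded solution is H\"older continuous \cite{Ko}, and smooth off $D$ \cite{BBEGZ}.

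We smooth the equation as in \cite{CDS,Yao}, replacing $|S_i|^2$ by $|S_i|^2+\epsilon$. If $\mu\geq0$, we also replace $\varphi$ on the right by smooth $\omega_0$-plurisubharmonic functions converging to $\varphi$ uniformly, and smoothly off $D$, and we normalize the volume. Let $\omega_\epsilon$ be the smooth solutions. Their potentials are uniformly H\"older and converge uniformly to $\varphi$ \cite{Ko}. Since $\ddb\log(|S_i|^2+\epsilon)\ge-C\omega_0$, the Chern--Lu inequality gives
\[
\omega_\epsilon\ge c\,\omega_0,\qquad Ric(\omega_\epsilon)\ge-C\omega_\epsilon+\sum\gamma_i\ddb\log(|S_i|^2+\epsilon)\geq -C'\omega_\epsilon,
\]
and $\omega_\epsilon\to\omega$ smoothly off $D$. A H\"older bound on the potential implies a H\"older bound on the distance \cite{Li}. So the distances subconverge uniformly to a distance $d$ with
\begin{equation}\label{holder}
c\,d_{\omega_0}\le d\le C d_{\omega_0}^{\alpha}.
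\end{equation}
Thus $(X,d)$ is a non-collapsed Ricci limit space, locally isometric to $\omega$ off $D$.

From now on we work in a coordinate ball $U$ where $D=\bigcup_EH_i$ and $\omega=\ddb\phi$ with $\phi$ bounded. Base points stay in a fixed compact part of $U$. After multiplying $\omega$ by a constant, all the balls $B(x,r)$ of $d$ used below lie in $U$. Constants $c,C,\kappa>0$ do not depend on the base point or the scale.

\subsection{Rough geometry}
A \emph{blow-up} is a pointed limit of $(X,r_j^{-1}d,x_j)$ with $r_j\to0$. A blow-up of a blow-up is again a blow-up. On $X$ and its blow-ups we use the theory of Cheeger and Colding \cite{CC} and the following standard facts.

Harmonic functions satisfy the gradient estimate. If $\Delta u\ge-1$ on a unit ball, then on smaller balls we have the mean value inequality $\sup u\le C(1+\int u^+)$ and, when $u\le 0$, the weak Harnack inequality $\int|u|\le C(1+\inf|u|)$. A sequence of such functions that is bounded above and does not tend to $-\infty$ subconverges in $L^1_{loc}$, with weak convergence of Laplacians. Passing to the limit from $\omega_\epsilon$, we see that holomorphic functions $f$ are harmonic, $\log|f|$ is subharmonic, and $\Delta\phi=n$. By Bochner's formula, $\Delta\log|\sigma|\ge-C$ for holomorphic forms $\sigma$.

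Let $\mathcal G\simeq d(x,\cdot)^{2-2n}$ be a local Green function with pole $x$. Fix a smooth convex $\Phi$ that vanishes on $(-\infty,1]$ and has slope one on $[2,\infty)$. Put $w_s=\lambda\Phi(\mathcal G/\lambda)$, where $\lambda=C_1e^{(2n-2)s}$ and $C_1$ is large. With $r=e^{-s}$, the measure $\Delta w_s+\delta_x$ is a probability measure on $B(x,r)$ with density at most $Cr^{-2n}$. Let $\cA_su$ be the average of $u$ for this measure, and let $\pi_s=-\partial_sw_s\ge0$. Then
\begin{equation}\label{avg}
\frac d{ds}\cA_su=-\int\pi_s\,\Delta u .
\end{equation}
The function $\pi_s$ is supported in $B(x,r)$, is at least $cr^{2-2n}$ on $B(x,cr)$, and satisfies $\pi_s+r|\nabla\pi_s|+r^2|\Delta\pi_s|\le Cr^{2-2n}$.

We quote two deeper results.
\begin{itemize}
\item (Liu--Sz\'ekelyhidi \cite[\S1]{LS}.) Given $\epsilon>0$ there is $\delta>0$ with this property. If a unit ball in a K\"ahler manifold with $Ric>-1$ is $\delta$-close to the Euclidean ball, then the integral of the scalar curvature over the half ball is less than $\epsilon$.
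\item (Cheeger--Jiang--Naber \cite[\S1]{CJN}.) In a non-collapsed Ricci limit space of dimension $2n$, the set of points of volume density at most $1-\epsilon_0$ is $(2n-2)$-rectifiable. Its part in a ball of radius $R\le 1$ is covered by $C(R/r)^{2n-2}$ balls of radius $r\le R$. At $\mathcal H^{2n-2}$-almost every one of its points, every tangent cone splits off $\mathbb R^{2n-2}$.
\end{itemize}

\begin{lem}\label{mass}
There is $\epsilon_0>0$ such that the volume density at every point of $D$ is at most $1-\epsilon_0$. The measures $\varrho_i=\Delta\log|\ell_i|$ satisfy $\varrho_i(B(x,R))\le CR^{2n-2}$.
\end{lem}

\begin{proof}
Let $x\in H_i$. By \eqref{holder} and the weak Harnack inequality, $-Cs-C\le\cA_s\log|\ell_i|\le-s+C$. So \eqref{avg} gives
\begin{equation}\label{mean}
cs-C\le\int_0^se^{(2n-2)u}\varrho_i(B(x,e^{-u}))\,du\le Cs+C .
\end{equation}
If the density at $x$ were close to one, all small balls about $x$ would be nearly Euclidean. The result of \cite{LS}, applied to $\omega_\epsilon$, would then contradict the lower bound in \eqref{mean}.

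Now let $Y=H_i\cap B(x,R)$, with $x$ arbitrary. The covering bound and the Cauchy--Schwarz inequality give, for $r\le R$,
\[
\int_Yr^{2-2n}\varrho_i(B(x',r))\,d\varrho_i(x')\ge cR^{2-2n}\varrho_i(Y)^2 .
\]
Average over $-\log R\le -\log r\le s$, use the upper bound in \eqref{mean}, and let $s\to\infty$.
\end{proof}

In particular $D$ stays away from the regular points of a blow-up. So the regular set is open, and the convergence of the Einstein metrics and complex structures is smooth there \cite{An}.

\section{Uniform Laplacian Estimate}

\subsection{The local model metric}
For disjoint $P,Q\subset E$ write $\rk_QS=\rk(S\cup Q)-\rk Q$. We say that $P/Q$ is \emph{semistable} of slope $\theta$ if $\gamma(S)\le\theta\rk_QS$ for all $S\subset P$, with equality for $S=P$. It is \emph{stable} if the inequality is strict for the other nonempty $S$.

\begin{lem}\label{flow}
The process defining the $b_i(t)$ has a bounded number of steps, and all speeds are at most some $\theta_0<1$. There is an independent set $B\subset E$ with $\sum_Bb_i=\sum_E\gamma_ia_i$.

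If $G\setminus Q$ is a block of slope $\theta>0$ and $P$ is the set of its elements of nonzero weight, then $P\cup Q$ spans $G$ and $P/Q$ is semistable of slope $\theta$. For generic weights $P/Q$ is stable, and no other block has slope $\theta$.
\end{lem}

\begin{proof}
Rank is submodular, so the flats of maximal slope in a step are closed under joins, and the refinement is well defined. The slopes within a step strictly decrease. Hence the superlevel sets of $b(t)$ remain flats. Maximality of the slope gives the spanning and semistability statements. If equality held for a proper nonempty $S\subset P$, the pair $S$, $P\setminus S$ would violate genericity. So would another block of slope $\theta$.

List the speeds, each with multiplicity the rank of its block. When blocks are recomputed, a step $Q\subset G$ is a union of old blocks. Let $G'$ be an intermediate flat with $\rk_QG'=k$. Intersecting $G'$ with the old chain shows that the weight of $G'\setminus Q$ is at most the sum of the $k$ largest old speeds in this step. So the largest speed never increases, and it is initially less than one by \eqref{klt}.

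While the weights are constant, the new list in each step is majorized by the old one. Either all these lists are unchanged, or the sum of the squares of the speeds drops, which can happen only a bounded number of times. As long as the lists are unchanged, the values of $b(t)$, with multiplicities, move along at most $n$ straight lines. These cross at most $n^2$ times.

Finally, $\max_B\sum_Bb_i(t)$, taken over bases, is attained by a basis adapted to the chain. Its derivative is therefore $\gamma(\{i:a_i>t\})$, whose integral is $\sum\gamma_ia_i$.
\end{proof}

\subsection{The Bochner inequality across the divisor}
In this subsection $Z$ is $X$ or a blow-up. On a ball of $Z$ we are given functions $f_i\not\equiv0$, $i\in E$, that are locally uniform limits of constant multiples of the $\ell_i$. The measures $\Delta\log|f_i|$ inherit the bound of Lemma \ref{mass}, and are supported where the density is at most $1-\epsilon_0$.

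First let $Z=T$ be the product of $\mathbb R^{2n-2}$ and a cone of angle $2\pi\beta<2\pi$. The limit complex structure commutes with the holonomy. So $T=\C\times\C^{n-1}$, with coordinates $(z,w)$ and K\"ahler potential $\rho=|z|^{2\beta}+|w|^2$. By Hurwitz's theorem the $f_i$ have no zeros on $T^*=\{z\ne0\}$. Near the origin $f_i$ is therefore $z^{m_i}$ times a unit.

\begin{lem}\label{angle}
$\sum\gamma_im_i=1-\beta$.
\end{lem}

\begin{proof}
After a further blow-up we may assume $f_i=z^{m_i}$ on $T$. Put $a=\sum\gamma_im_i$. Let $\omega_j=\ddb\phi_j$ be the rescaled metrics, and let $\psi_j=\sum\gamma_i\log|f_{i,j}|^2\to a\log|z|^2$. By \eqref{MA}, a constant multiple of the coordinate $n$-form of $U$ has squared norm comparable to $e^{\psi_j}$. It subconverges on $T^*$ to $h\,dz\wedge dw$, with $h$ holomorphic and $|h|\simeq|z|^{a-1+\beta}$. Thus $a-1+\beta$ is an integer, and it suffices to prove $a<1$.

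Suppose $a\ge1$. We use the transplanting argument of \cite{DS,CDS}. The curvatures of the Hermitian line bundles $(\mathcal O,e^{-\phi_j})$ converge on $T^*\cong\C^*\times\C^{n-1}$. After gauge transformations, the bundles therefore subconverge there to $(\mathcal O,|z|^{2\vartheta}e^{-\rho})$ for some $\vartheta\in[0,1)$. Since $a+\vartheta\geq 1$ and $\{z=0\}$ has zero capacity, we can choose a cut-off $\chi\in C_c^\infty(T^*)$, equal to one on a fixed set $\Omega=\{1/2\le|z|\le1,\ |w|\le1\}$, that makes
\[
\int_T|\bar\partial\chi|^2|z|^{2(a+\vartheta-1)}e^{-\rho}
\]
as small as we like.

Transplant the section $\chi/z$ to $U\setminus D$. Correct it by H\"ormander's theorem on this pseudoconvex domain, with weight $\phi_j$ and Lebesgue measure, suitably scaled so as to be comparable to $e^{\psi_j}\omega_j^n$. We obtain holomorphic functions $h_j$ with $\int|h_j|^2e^{\psi_j-\phi_j}\omega_j^n\le C$. They are square integrable, so they extend across $D$. As sections they subconverge on $T^*$ to a holomorphic $h_\infty$ that is as close as we like to $1/z$ in $L^2(\Omega)$.

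The function $u_j=\log|h_j|^2-\phi_j$ satisfies $\Delta u_j\ge-n$ and $u_j^+\le e^{u_j+\psi_j}+|\psi_j|$. By the mean value inequality it is locally bounded above, uniformly in $j$. So $|h_\infty||z|^\vartheta$ is locally bounded, and $h_\infty$ is holomorphic across $z=0$. Such a function is orthogonal to $1/z$ on $\Omega$, a contradiction.
\end{proof}

\begin{prop}\label{bochner}
Let $\sigma\not\equiv0$ be a wedge product of differentials of limits of affine functions, and suppose $\sigma\wedge df_i=0$ for all $i\in J\subset E$. Then
\[
\Delta\Big(\log|\sigma|-\sum_{J}\gamma_i\log|f_i|\Big)\ge-C,
\]
and $C=0$ if $Z$ is a blow-up.
\end{prop}

\begin{proof}
Both $\varrho_\sigma=\Delta\log|\sigma|+C\vol$ and $\varrho_J=\sum_J\gamma_i\Delta\log|f_i|$ are positive measures. Let $\varrho_\sigma-\varrho_J=\varrho_+-\varrho_-$ be the Jordan decomposition, and suppose $\varrho_-\ne0$. The measure $\varrho_-$ is bounded by a multiple of $\mathcal H^{2n-2}$ on a rectifiable set of locally finite measure. By \cite{CJN} and the density theorem for such sets \cite{Ki}, there is a point $x$ at which all tangent cones have the form $T$, and
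\[
r^{2-2n}\varrho_-(B(x,r))\to c>0,\qquad r^{2-2n}\varrho_+(B(x,r))\to0 .
\]

By \eqref{avg}, $\sigma$ and all the $f_i$ vanish to finite order at $x$. So there are radii $r_j\to0$ such that their suprema on $B(x,r_j)$ and on $B(x,r_j/2)$ are comparable. Normalize and pass to the limit. On the unit ball of $T$ we obtain a bounded holomorphic form $\bar\sigma\not\equiv0$ and functions $\bar f_i=z^{m_i}\cdot\text{unit}$. The Laplacian of
\[
u=\log|\bar\sigma|-\sum_J\gamma_i\log|\bar f_i|
\]
is a nonzero negative measure.

We show that $u$ is in fact subharmonic. This is clear if $m_i=0$ for all $i\in J$. Otherwise take $i\in J$ with $m_i>0$, and use $z'=\bar f_i^{1/m_i}$ as a local coordinate along $z=0$. The coefficients of $\bar\sigma$ are $O(|z|^{\beta-1})$, so they are holomorphic across $z=0$. Since $\bar\sigma\wedge dz'=0$, the form $\bar\sigma$ is divisible by $dz'$, and $|\bar\sigma|\le C|z|^{1-\beta}$. By Lemma \ref{angle}, $u$ is locally bounded above. It is subharmonic off $z=0$, hence everywhere. This is a contradiction.
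\end{proof}

\subsection{Linear coordinates at every scale}
Fix a base point $x$. For a linear form $\xi$ put
\[
\|\xi\|_s=\sup_{x'\in B(x,e^{-s})}|\xi(x'-x)|,\qquad M_i(s)=|\ell_i(x)|+\|\ell_i\|_s .
\]
Let $K_s\subset\C^n$ be the unit ball of the dual norm. The gradient estimate gives
\begin{equation}\label{grad}
e^{s'}\|\xi\|_{s'}\le Ce^s\|\xi\|_s\quad(s'\ge s),\qquad |d\xi|(x)\le Ce^s\|\xi\|_s .
\end{equation}
Choose a Hermitian norm within a factor $\sqrt n$ of $\|\cdot\|_s$. We use it to measure wedge products, and we let $y=(y_1,\dots,y_n)$ be orthonormal coordinates for it, centered at $x$. Put
\[
\hat\omega=e^{2s}\omega,\qquad\hat\ell_i=\ell_i/M_i(s),\qquad\hat\nu=\prod|\hat\ell_i|^{-2\gamma_i}.
\]
Fix $p\in(1,3/2)$ such that $p\gamma(S)<k$ whenever $S\subset E$ and $k$ is an integer with $\gamma(S)<k$.

\begin{prop}\label{affine}
We have $\|\xi\|_s\le C\|\xi\|_{s+1}$ and $\int_{x+2K_s}\hat\nu^p\,dV_y\le C$. On $B(x,e^{-s})$,
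\[
|dy_a|_{\hat\omega}\le C,\qquad|dy_1\wedge\dots\wedge dy_n|^2_{\hat\omega}\simeq\hat\nu^{-1}.
\]
\end{prop}

\begin{proof}
Let $\nu=\prod|\ell_i|^{-2\gamma_i}$, and define
\begin{align*}
\cD(s)&=\log\vol K_s-2\sum\gamma_i\log M_i(s)+2ns,\\
\cD_p(s)&=\tfrac1p\log\int_{x+K_s}\nu^p+\big(1-\tfrac1p\big)\log\vol K_s+2ns .
\end{align*}
The difference $\cD_p-\cD\geq 0$ is $1/p$ times the logarithm of the mean of $\hat\nu^p$ on $x+K_s$. By \eqref{MA},
\begin{equation}\label{jac}
|dy_1\wedge\dots\wedge dy_n|^2_{\hat\omega}\simeq e^{-\cD}\hat\nu^{-1}.
\end{equation}
Non-collapsing gives $\cD_p\ge-C$. Since $K_s$ decreases, for $\tau\geq0$ we have
\begin{equation}\label{drop}
0\le\big(1-\tfrac1p\big)\log\frac{\vol K_s}{\vol K_{s+\tau}}\le\cD_p(s)-\cD_p(s+\tau)+2n\tau .
\end{equation}

It suffices to prove $\cD_p\le C$. Indeed, \eqref{drop} then gives the doubling of $\|\cdot\|_s$, and hence the bound on $dy_a$. The weak Harnack inequality provides a point of the ball where $\hat\nu\le C$, so \eqref{jac} gives $\cD\ge-C$. Thus $\cD$ and $\cD_p-\cD$ are bounded. To pass from $K_s$ to $2K_s$, note that $2K_s\subset K_{s-C}$ by \eqref{grad}.

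\emph{Step 1: a limit cone.} Suppose $\cD_p$ is unbounded. It is continuous in $s$, bounded at the initial scale, and increases with speed at most $2n$. Take a base point $x_j$ at which it reaches $3j^2$. Consider the last earlier scales at which it equals $kj$, for $j\le k\le2j$. These scales are at least $j/2n$ apart. By the Bishop--Gromov inequality, for one of them, $s_j$, the volume ratio changes by $o(1)$ over $|s-s_j|\le j/4n$. So the spaces $(X,e^{s_j}d,x_j)$ subconverge to a metric cone $(Z,o)$, and
\begin{equation}\label{last}
\cD_p(s_j+\tau)\ge\cD_p(s_j)\to\infty\qquad(0\le\tau\le j/2n).
\end{equation}

By \eqref{drop}, the coordinates $y_a$ at scale $s_j$ converge on $B(o,1)$ to harmonic functions that are linearly independent on every ball about $o$. After a linear change, their leading homogeneous terms $\bar y_a$ at $o$ are linearly independent. They have degrees $t_a\ge1$. The limit of $\hat\ell_i$ has a leading term $\bar f_i$ of degree $d_i$. It is either a nonzero constant or a nonzero combination of the $\bar y_a$ with $t_a=d_i$.

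By a diagonal argument the $\bar y_a$ and $\bar f_i$ are themselves limits of affine functions and of multiples of the $\ell_i$. So Proposition \ref{bochner} applies to them. On a cone, a subharmonic function that changes by $e\log\lambda$ under dilation by $\lambda$ has $e\ge0$, and it is constant if $e=0$. We obtain the following. If $\sigma=d\xi_1\wedge\dots\wedge d\xi_m\not\equiv0$, where the $\xi_a$ are homogeneous combinations of the $\bar y_a$, then
\begin{equation}\label{lich}
\sigma\wedge d\bar f_i=0\ \text{ for all } i\in J\quad\Longrightarrow\quad\sum_{a=1}^m(\deg\xi_a-1)\ge\sum_J\gamma_id_i .
\end{equation}

\emph{Step 2: the limit arrangement is klt.} Let $S$ be a nonempty set of indices with $d_i=t>0$, and let $k$ be the dimension of the span of the $\bar f_i$, $i\in S$. Apply \eqref{lich} to a maximal nonzero wedge product of these $d\bar f_i$. It gives $t\gamma(S)\le k(t-1)$, so $p\gamma(S)<k$. Different degrees involve different variables. So the same inequality holds for any nonempty set of indices with $d_i>0$.

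By Edmonds' description of the matroid polytope \cite{Ed}, the vector $(p\gamma_i)_{d_i>0}$ is a constant less than one times a convex combination of indicator vectors of independent sets. H\"older's inequality then bounds the integral of $\prod|\bar f_i|^{-2p\gamma_i}$ over bounded sets of $\C^n$. The bound is uniform under small perturbations of the $\bar f_i$ as affine functions.

\emph{Step 3: a contradiction.} Fix $\tau$ large and let $j\to\infty$. In the coordinates $e^{t_a\tau}y_a$, the body $K_{s_j+\tau}$ is comparable to the unit ball, and the $\hat\ell_i$ are close to multiples of the $\bar f_i$. Hence, with constants independent of $\tau$,
\[
\cD_p(s_j+\tau)\le\cD(s_j+\tau)+C,\qquad
\cD(s_j+\tau)=\cD(s_j)+2\tau\Big(\sum\gamma_id_i-\sum(t_a-1)\Big)+O(1).
\]
Together with \eqref{last}, this has two consequences. First,
\begin{equation}\label{rev}
\sum_{a=1}^n(t_a-1)\le\sum\gamma_id_i .
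\end{equation}
Second, $\cD(s_j+\tau)\to\infty$, so that $d\bar y_1\wedge\dots\wedge d\bar y_n\equiv0$ by \eqref{jac}.

If $\xi\ne0$ is a combination of the $\bar y_a$ of degree one, then $\log|d\xi|$ is subharmonic and dilation invariant, hence constant. So the differentials of these $\bar y_a$ are pointwise independent. Extend their wedge product to a maximal nonzero product $\sigma$ of the $d\bar y_a$. At least one index is left out, and it has $t_a>1$. By maximality $\sigma\wedge d\bar f_i=0$ for all $i$. Now \eqref{lich} contradicts \eqref{rev}.
\end{proof}

We record three consequences. The first is that a wedge product $\sigma$ of $k$ differentials of orthonormal linear forms satisfies
\begin{equation}\label{had}
c\,\hat\nu^{-1/2}\le|\sigma|_{\hat\omega}\le C\qquad\text{on }B(x,e^{-s}),
\end{equation}
by Hadamard's inequality. Since $\hat\omega^n\simeq\hat\nu\,dV_y$ and $\hat\nu^p$ has bounded integral, the second follows:
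\begin{equation}\label{eval}
\begin{aligned}
\cA_s\log|d\xi_1\wedge\dots\wedge d\xi_k|&=\log\|\xi_1\wedge\dots\wedge\xi_k\|_s+ks+O(1),\\
\cA_s\log|\ell_i|&=\log M_i(s)+O(1).
\end{aligned}
\end{equation}
The third is that, for a small $c_0>0$,
\begin{equation}\label{lower}
|\ell_i(x)|\le c_0\|\ell_i\|_s\quad\Longrightarrow\quad\int\pi_s\,d\varrho_i\ge c .
\end{equation}
To see this, fix $s'=s+C$ such that $\pi_s\ge ce^{(2n-2)s}$ on $B(x,e^{-s'})$. By \eqref{grad} and \eqref{eval}, $\cA_u\log|\ell_i|$ drops by at least one between $u=s'$ and $u=s'+C$. By \eqref{avg} this ball has $\varrho_i$-mass at least $ce^{-(2n-2)s}$. In particular $\varrho_i(B(x,r))\simeq r^{2n-2}$ for $x\in H_i$.

\subsection{Differential inequality}
In Proposition \ref{bochner} the hyperplanes are exactly annihilated by $\sigma$. We need a version in which this holds only approximately, with an error that is a power of the angle. In the next lemma, and in the proof of the proposition after it, we use the metric $\hat\omega$. We measure affine functions by the Hermitian norm of their coefficients in $y$.

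\begin{lem}\label{remez}
If an affine function $q$ has distance one from $\C\ell_i$, then
\[
\varrho_i\big(B(x,1)\cap\{|q|\le\delta\}\big)\le C\delta^\kappa .
\]
\end{lem}

\begin{proof}
For $x'\in H_i\cap B(x,2)$ and $r\le1$, put $N(x',r)=\inf_{\lambda\in\C}\sup_{B(x',r)}|q-\lambda\ell_i|$. Doubling gives $N(x',r)\ge cr^C$. We claim that $|q|\ge cN(x',r)$ at some point of $H_i\cap B(x',r/2)$.

Otherwise there is a limit $Z$ with normalized coordinates $y$, in which two linearly independent affine functions of $y$ vanish on the support of the nonzero measure $\Delta\log|f_i|$ in $B(o,1/2)$. Blow up at a point of this support whose tangent cones have the form $T$, and normalize the coordinates again. The estimates of Proposition \ref{affine} and \eqref{lower} persist. So the new coordinates $\bar y$ map an open part of $\{z=0\}$ into an affine subspace of codimension two. But Lemma \ref{angle} gives $|d\bar y_1\wedge\dots\wedge d\bar y_n|\simeq|z|^{1-\beta}\simeq|dz\wedge dw|$. Thus $\bar y$ is a local biholomorphism along $z=0$, a contradiction.

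By the claim and the gradient estimate, every ball of $H_i$ of radius $r\in[C\delta^{1/C},1]$ contains a ball of $H_i$ of radius $cr$ that misses $Y=H_i\cap B(x,1)\cap\{|q|\le\delta\}$. Balls of $H_i$ have measure comparable to $r^{2n-2}$. So the measure of the $(cr/2)$-neighborhood of $Y$ is at most $1-c'$ times that of its $2r$-neighborhood. Iterating proves the lemma.
\end{proof}

\begin{prop}\label{flux}
Let $\xi_1,\dots,\xi_k$ be independent linear forms, and let $\sigma=d\xi_1\wedge\dots\wedge d\xi_k$. Suppose that each $\ell_j$, $j\in J$, has $\|\cdot\|_s$-distance at most $\eta\|\ell_j\|_s$ from their span. Then
\[
\int\pi_s\,\Delta\Big(\log|\sigma|-\sum_J\gamma_j\log|\ell_j|\Big)\ge-C(\eta^\kappa+e^{-2s}).
\]
\end{prop}

\begin{proof}
By Lemma \ref{mass} we may assume that $\eta>0$ is small. Discard the hyperplanes that miss $B(x,1)$, and normalize the remaining $\hat\ell_j$ to have norm one. For $i\ne j$ in $J$ write
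\[
\hat\ell_i=c_{ij}\hat\ell_j+e_{ij}q_{ij},
\]
where $q_{ij}$ is a unit affine function orthogonal to $\hat\ell_j$ and $e_{ij}>0$. Let $N_0$ be a large constant, fixed below. For one of the values $\delta=\eta^{(2N_0)^{-l}}$, $1\le l\le|E|^2+1$, no $e_{ij}$ lies in $(\delta^{N_0},\delta^{1/2})$. The relation $e_{ij}\le\delta^{N_0}$ then divides $J$ into \emph{clusters}, and $\eta\le\delta^{N_0}$.

The bound on $\int\hat\nu^p$ forces every cluster $P$ to have $\gamma(P)<1$ when $\delta$ is small. Hence $\gamma(P)\le1-2\kappa_0$, with $\kappa_0>0$ depending only on the weights.

Take a partition of unity $\chi_\alpha(y)$ subordinate to $O(\delta^{-2n})$ Euclidean balls $B_\alpha$ of radius $\delta$. By Proposition \ref{affine}, $|\Delta(\pi_s\chi_\alpha)|\le C\delta^{-2}$. Call $B_\alpha$ \emph{bad} if it meets one of the sets $\{|\hat\ell_j|+|q_{ij}|\le\delta^{1/4}\}$. For any $l$, one of the functions $\hat\ell_j$, $q_{ij}$ has distance at least $c$ from $\C\ell_l$. So Lemma \ref{remez} shows that the bad balls have total $\varrho_l$-mass at most $C\delta^\kappa$. On the bad balls, and on balls that meet no $H_j$ with $j\in J$, we simply use $\Delta\log|\sigma|\ge-Ce^{-2s}$.

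Let $B_\alpha$ be a good ball that meets $H_j$, and let $P$ be the cluster of $j$. If $i\in J\setminus P$, then $|\hat\ell_i|\ge\frac12\delta^{3/4}-C\delta>0$ on $B_\alpha$. For distinct $i,l\in P$ we have
\begin{equation}\label{sep}
e_{il}\le\min\big\{\delta^{N_0},\ 2\delta^{-1/4}(|\hat\ell_i|+|\hat\ell_l|)\big\}\qquad\text{on }B_\alpha .
\end{equation}
In particular the hyperplanes of $P$ are disjoint there.

After scaling $\sigma$, write $\sigma=d\xi\wedge\tau$. Here $\xi$ is the projection of the linear part of $\hat\ell_j$ to the span of the $\xi_a$, and $\tau$ is a wedge product of orthonormal forms orthogonal to $\xi$. Put $w_i=|d\hat\ell_i\wedge\tau|$ for $i\in P$. Then $|w_i-w_l|\le Ce_{il}$ and $|w_i-|\sigma||\le C\delta^{N_0}$. We glue these functions in the manner of Richberg. Set $\Pi=\prod_P|\hat\ell_l|^{\gamma_l}$ and
\[
F_i=\frac{w_i}{\Pi}+\Lambda\sum_{l\in P\setminus\{i\}}|\hat\ell_l|^{\kappa_0},\qquad
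F=\max\Big\{F_i:\ |\hat\ell_i|\le2\min_{l\in P}|\hat\ell_l|\Big\}.
\]
By Proposition \ref{bochner}, $\Delta\log F_i\ge-Ce^{-2s}$ away from the hyperplanes $H_l$, $l\in P\setminus\{i\}$.

Consider a point where $|\hat\ell_i|=2|\hat\ell_l|=2u$ and $u$ is the minimum. By \eqref{sep},
\[
F_l-F_i\ge\Lambda(2^{\kappa_0}-1)u^{\kappa_0}-Ce_{il}u^{2\kappa_0-1}\ge\big(c\Lambda-C\delta^{N_0\kappa_0-1}\big)u^{\kappa_0}.
\]
This is positive for $\Lambda=C'\delta^{N_0\kappa_0-1}$. So $F_i$ does not contribute to the maximum near the edge of its domain, and $\Delta\log F\ge-Ce^{-2s}$ on $B_\alpha\cap B(x,1)$.

We have $|\Pi F-|\sigma||\le C\Lambda$, and both $\Pi F$ and $|\sigma|$ are at least $c\hat\nu^{-1/2}$ by \eqref{had}. Therefore
\[
\big|\log(|\sigma|/\Pi)-\log F\big|\le\log(1+C\Lambda\hat\nu^{1/2})\le C\Lambda^{2p-2}\hat\nu^{p-1}.
\]
The right side has $L^1(\hat\omega^n)$ norm at most $C\Lambda^{2p-2}$. Integrate against $\Delta(\pi_s\chi_\alpha)$ and sum over the good balls. The total error is at most $C\delta^{-2n-2}\Lambda^{2p-2}+Ce^{-2s}$, and the first term is at most $C\delta$ if $N_0$ is large.
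\end{proof}

\subsection{Iteration over the scales}
Fix $x\notin D$ and put $g_i(s)=-s-\log\|\ell_i\|_s$. By \eqref{holder} and \eqref{grad},
\begin{equation}\label{g}
g_i(0)\ge-C,\qquad g_i(s')\ge g_i(s)-C\quad(s'\ge s),\qquad|d\ell_i|(x)\le Ce^{-g_i(s)} .
\end{equation}
The next proposition says that $g_i$ grows at least as fast as the model predicts.

\begin{prop}\label{key}
Let $P/Q$ be semistable of slope $\theta\in(0,1)$. On an interval $[t_0,t_1]$ let $b(t)$ be affine of slope $\theta$, with $s(t)=t-b(t)\ge0$, and let $\Gamma(t)\ge0$ be affine. Suppose that, for some $A\geq 0$,
\begin{align*}
g_j(s(t))&\ge b(t)+\Gamma(t)-A&&(j\in Q,\ t_0\le t\le t_1),\\
g_i(s(t_0))&\ge b(t_0)-A,\qquad a_i\ge t_1-A&&(i\in P).
\end{align*}
Then for $i\in P$ and $t\in[t_0,t_1]$,
\[
g_i(s(t))\ge b(t)-A-C\log(2+t_1-t_0).
\]
If $P/Q$ is stable, and either $Q=\emptyset$ or $|\Gamma'|\ge c$, the logarithm can be replaced by one.
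\end{prop}

\begin{proof}
Write $s=s(t)$ and $r=\rk_QP$. For $I\subset E$ let $\ell_I$ be the wedge product of the $\ell_i$, $i\in I$. For a $k$-form $\xi$ put $v(\xi)=-\log\|\xi\|_s-kt$. Then $v_i:=v(\ell_i)=g_i(s)-b(t)$, and we must bound $m=\min_Pv_i$ from below.

\emph{Step 1: linear algebra.} On the span of $P\cup Q$, diagonalize the Hermitian norm at scale $s$ with respect to a fixed Hermitian norm. Let $v_{(1)}\le v_{(2)}\le\cdots$ be the values of $v$ on the resulting fixed-norm unit vectors, and put $N_k=v_{(1)}+\dots+v_{(k)}$. For $I\subset P$ with $|I|=k$,
\[
v(\ell_I)\ge N_k-C,\qquad v(\ell_I)\ge\sum_Iv_i-C .
\]
The hypothesis on $Q$ gives $v_{(r+1)}\ge\Gamma-A-C$, where $v_{(r+1)}=\infty$ if $Q=\emptyset$.

Let $C_0$ be a large constant. If $m\le-A-C_0$, then $v_{(1)}=m+O(1)$. If $v_{(k)}\le-A-C_0$, then every basis $B$ of $P/Q$ contains a set $I$ with $v(\ell_I)\le N_k+C$. Indeed, some $k$-subset of the union of $B$ and a basis of $Q$ has this property, and a subset that meets $Q$ has $v\ge N_{k-1}-A-C$.

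\emph{Step 2: a Lyapunov function.} By \cite{Ed}, semistability means that
\[
(\gamma_i)_{i\in P}=\theta\sum_Bc_B1_B,\qquad c_B>0,\quad\sum_B c_B=1,
\]
for some family of bases $B$ of $P/Q$. In the stable case this point is interior to the base polytope, which has dimension $|P|-1$, and we use all bases. For $|I|=k$ define
\[
V_I=-\cA_s\log|d\ell_I|-k\,b(t),\qquad U_i=-\cA_s\log|\ell_i|-t .
\]
By \eqref{eval}, $V_I=v(\ell_I)+O(1)$ and $U_i=\min(v_i,a_i-t)+O(1)$. Hence
\begin{equation}\label{two}
(1-\theta)\big(v(\ell_I)-km\big)-C\le V_I-\theta\sum_IU_i-(1-\theta)km\le v(\ell_I)-km+C,
\end{equation}
where the second inequality requires $m\le-A$. For large numbers $\Theta$ and $R$, put $R_k=\Theta^kR$ and
\[
L_k=\frac1{k(1-\theta)}\sum_Bc_B\min_{I\subset B,\,|I|=k}\Big(V_I-\theta\sum_IU_i\Big),\qquad L=\min_{1\le k\le r}(L_k-R_k).
\]
These functions are locally Lipschitz in $t$. By \eqref{two}, $L_k\ge m-C$ always, and $L_1\le m+C$ when $m\le-A-C_0$. It therefore suffices to bound $L$ from below. Initially $L\ge-A-R_r-C$.

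\emph{Step 3: a gap.} Consider a time at which $L\le-A-R_{r+2}$, so that $m\le-A-R_{r+1}$. Let $k$ attain the minimum in $L$, let the sets $I_B$ attain the minima in $L_k$, and put $J=\bigcup_BI_B$. Since $L_k\le L_1+R_k$, \eqref{two} gives
\[
v(\ell_{I_B})\le km+CR_k\quad\text{for all }B,\qquad v_j\le m+CR_k\quad\text{for all }j\in J .
\]
We claim that $v_{(k+1)}\ge m+cR_{k+1}$. This is clear if $k=r$, or if $v_{(k+1)}>-A-C_0$. In the remaining case, Step 1 and \eqref{two} give
\[
R_{k+1}-R_k-C\le L_{k+1}-m\le C(v_{(k+1)}-m)+C,
\]
which proves the claim. For $j\in J$ and any $B$ we conclude that
\[
\frac{\|\ell_{I_B}\wedge\ell_j\|_s}{\|\ell_{I_B}\|_s\|\ell_j\|_s}\le C\exp\big(m-v_{(k+1)}+CR_k\big).
\]
None of these constants depends on $\Theta$ or $R$, and we now fix $\Theta$ large. Then Proposition \ref{flux} applies to each $\sigma=d\ell_{I_B}$ and the set $J$, with $\eta=e^{-R}$. If $k=r$ we can take $\eta=e^{-R-\Gamma}$, and $\eta=0$ if in addition $Q=\emptyset$.

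\emph{Step 4: the derivative.} By \eqref{avg}, $U_j'+1=(1-\theta)\int\pi_s\,d\varrho_j\ge0$. Proposition \ref{flux} says that
\[
V_{I_B}'+k\theta\ge\sum_J\gamma_j(U_j'+1)-C(\eta^\kappa+e^{-2s}).
\]
Put $\gamma'=\theta\sum c_B1_{I_B}$. Then $\gamma'_j\le\gamma_j$ and $\sum\gamma'_j=k\theta$. At almost every time under consideration we obtain
\begin{equation}\label{der}
k(1-\theta)L'\ge\sum_J(\gamma_j-\gamma_j')(U_j'+1)-C(\eta^\kappa+e^{-2s}).
\end{equation}
In general, take $R=C\log(2+t_1-t_0)$. The last term then has bounded integral over $[t_0,t_1]$, so $L\ge-A-R_{r+2}-C$ throughout. This proves the first assertion.

Now let $P/Q$ be stable, and suppose $k<r$. If $\gamma'=\gamma$ on $J$, then $|B\cap J|=k$ for every basis $B$. As the base polytope has dimension $|P|-1$, this forces $J=\emptyset$ or $J=P$, and both are impossible. So some $j\in J$ has $\gamma_j-\gamma_j'\ge\theta\min c_B$. For this $j$,
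\[
|\ell_j(x)|\le e^{A+v_j}\|\ell_j\|_s\le e^{-R}\|\ell_j\|_s,
\]
and \eqref{lower} gives $U_j'+1\ge c$. If $R$ is a large constant, the sum in \eqref{der} absorbs $C\eta^\kappa$. When $k=r$, the term $\eta^\kappa$ is zero or at most $e^{-\kappa\Gamma}$, and it has bounded integral by hypothesis. So a constant $R$ suffices.
\end{proof}

\section{The Current Equation}

\begin{proof}[Proof of Theorem \ref{main}]
The density in \eqref{MA} is in $L^p$. A bounded solution therefore exists for $\mu\le0$ \cite{Ko,EGZ}, and for $\mu>0$ when the twisted K-energy is proper \cite{Be,BBEGZ,BDL}. This is part 1.

Let $\omega$ be any bounded solution, and fix $x\notin D$. We claim that for all $i\in E$ and $0\le t\le\max a_j$,
\begin{equation}\label{claim}
g_i\big(t-b_i(t)\big)\ge b_i(t)-A,
\end{equation}
where $A=C\log\cL$ in general and $A=C$ for generic weights. At $t=0$ this follows from \eqref{g}. We argue by induction over the steps of the process and, within a step, over the blocks in the order of the chain. By Lemma \ref{flow} there are boundedly many of these, so we may enlarge $A$ each time.

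Let $G\setminus Q$ be a block, and let $b(t)$ be the common value of its $b_i(t)$. If its slope is zero, \eqref{claim} follows from \eqref{g}. Otherwise let $P$ be the set of its elements of nonzero weight. If $Q\ne\emptyset$, let $\Gamma(t)\ge0$ be the gap between $b(t)$ and the value on the preceding block. For $j\in Q$ we have $t-b_j(t)\le t-b(t)$. So the induction hypothesis and \eqref{g} give
\[
g_j(t-b(t))\ge b_j(t)-A-C\ge b(t)+\Gamma(t)-A-C .
\]
Proposition \ref{key} now proves \eqref{claim} for $i\in P$. For generic weights its second assertion applies, by Lemma \ref{flow} and because only finitely many slopes can occur. The other forms in the block are fixed linear combinations of those in $P\cup Q$, so they satisfy \eqref{claim} too.

At the final time, \eqref{claim} and \eqref{g} give $|d\ell_i|_\omega(x)\le Ce^{A-b_i}$. Together with $\omega\ge c\,\omega_0$, this shows that
\[
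\omega_*\le Ce^{2A}\omega\qquad\text{at }x.
\]
On the other hand, Lemma \ref{flow} and \eqref{MA} give
\[
\omega_*^n\ge c\,e^{2\sum_Bb_i}\,\omega_0^n=c\prod|\ell_i|^{-2\gamma_i}\,\omega_0^n\ge c\,\omega^n .
\]
Comparing eigenvalues, $\omega\le Ce^{2(n-1)A}\omega_*$. This proves parts 2 and 3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
Let $E_t$ be the flat spanned by $\{j:a_j>t\}$, and put $\tilde a_i=\sup\{t:i\in E_t\}$. Then $a_i\le\tilde a_i\le a_i+C$, so we may integrate up to $\tilde a_i$ in the definition of $b_i$. Let $b_i(t)$ be the integral up to $t$. The irreducible components of $E_t$ are nested as $t$ grows. Hence $b_i(t)$ is the same for all $i$ in one component.

On each interval where $E_t$ is constant, apply the stable case of Proposition \ref{key} to each component $P$, with $Q=\emptyset$. This gives $|d\ell_i|_\omega(x)\le Ce^{-b_i}$. A basis $B$ adapted to the chain of flats $E_t$ meets every component in a basis. So
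\[
\sum_Bb_i=\int_0^\infty\gamma(E_t)\,dt=\sum\gamma_i\tilde a_i ,
\]
and we conclude as in the previous proof.
\end{proof}

For the diagonals, an irreducible flat consists of all pairs in a set of $k$ indices. It is stable and has slope $k\gamma/2$, which gives the formula in the introduction.

\section{Further Questions}

The complete statement would give a model up to quasi-isometry for all klt weights, and we have not reached it. For weights covered neither by Theorem \ref{main}(3) nor by Theorem \ref{stable}, we obtain only the comparison up to $\cL^N$. The loss arises from blocks that are semistable but not stable, and from neighboring blocks of equal slope. To find the correct factors one would need the sharp size of the error in Proposition \ref{flux}. By analogy with \cite{HKKP}, iterated logarithms may appear.

The linearity of the arrangement is used in Proposition \ref{affine}. We expect the same model to be valid whenever all scheme-theoretic intersections of the $D_i$ are smooth, but we have not proved this. Finally, our results concern quasi-isometry only. It remains to be seen whether the polynomial convergence of \cite{dBS,HS} holds uniformly along all strata for generic weights.

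\begin{thebibliography}{99}
\bibitem{An} M. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).
\bibitem{Be} R. Berman, \emph{A thermodynamical formalism for Monge-Amp\`ere equations, Moser-Trudinger inequalities and K\"ahler-Einstein metrics}, Adv. Math. 248 (2013).
\bibitem{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).
\bibitem{BDL} R. Berman, T. Darvas, C. H. Lu, \emph{Convexity of the extended K-energy and the large time behavior of the weak Calabi flow}, Geom. Topol. 21 (2017).
\bibitem{Br} S. Brendle, \emph{Ricci flat K\"ahler metrics with edge singularities}, Int. Math. Res. Not. (2013).
\bibitem{CGP} F. Campana, H. Guenancia, M. P\u{a}un, \emph{Metrics with cone singularities along normal crossing divisors and holomorphic tensor fields}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).
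\bibitem{CC} J. Cheeger, T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below, I--III}, J. Differential Geom. 46 (1997), 54 (2000).
\bibitem{CJN} J. Cheeger, W. Jiang, A. Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. 193 (2021).
\bibitem{CDS} X.-X. Chen, S. Donaldson, S. Sun, \emph{K\"ahler-Einstein metrics on Fano manifolds, I, II}, J. Amer. Math. Soc. 28 (2015).
\bibitem{ChS} X. Chen, S. Sun, \emph{Singularities of Hermitian-Yang-Mills connections and Harder-Narasimhan-Seshadri filtrations}, Duke Math. J. 169 (2020).
\bibitem{dBE} M. de Borbon, G. Edwards, \emph{Calabi-Yau metrics with cone singularities along intersecting complex lines: the unstable case}, arXiv:2006.06065.
\bibitem{dBP} M. de Borbon, D. Panov, \emph{Polyhedral K\"ahler cone metrics on $\C^n$ singular at hyperplane arrangements}, arXiv:2106.13224.
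\bibitem{dBS} M. de Borbon, C. Spotti, \emph{Calabi-Yau metrics with conical singularities along line arrangements}, arXiv:1712.07967.
\bibitem{DS} S. Donaldson, S. Sun, \emph{Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry}, Acta Math. 213 (2014).
\bibitem{Ed} J. Edmonds, \emph{Submodular functions, matroids, and certain polyhedra}, in Combinatorial Structures and their Applications, Gordon and Breach, 1970.
\bibitem{EGZ} P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Singular K\"ahler-Einstein metrics}, J. Amer. Math. Soc. 22 (2009).
\bibitem{Fu} K. Fujita, \emph{K-stability of log Fano hyperplane arrangements}, arXiv:1709.08213.
\bibitem{GMSY} J. Gauntlett, D. Martelli, J. Sparks, S.-T. Yau, \emph{Obstructions to the existence of Sasaki-Einstein metrics}, Comm. Math. Phys. 273 (2007).
\bibitem{Gu} H. Guenancia, \emph{K\"ahler-Einstein metrics with conic singularities along self-intersecting divisors}, arXiv:1503.00326.
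\bibitem{GP} H. Guenancia, M. P\u{a}un, \emph{Conic singularities metrics with prescribed Ricci curvature: general cone angles along normal crossing divisors}, J. Differential Geom. 103 (2016).
\bibitem{HKKP} F. Haiden, L. Katzarkov, M. Kontsevich, P. Pandit, \emph{Semistability, modular lattices, and iterated logarithms}, J. Differential Geom. 123 (2023).
\bibitem{HS} H.-J. Hein, S. Sun, \emph{Calabi-Yau manifolds with isolated conical singularities}, Publ. Math. IH\'ES 126 (2017).
\bibitem{JMR} T. Jeffres, R. Mazzeo, Y. Rubinstein, \emph{K\"ahler-Einstein metrics with edge singularities}, Ann. of Math. 183 (2016).
\bibitem{Ka} A. Karmakar, \emph{Donaldson-Sun theory in the conic case}, arXiv:2608.18432.
\bibitem{Ki} B. Kirchheim, \emph{Rectifiable metric spaces: local structure and regularity of the Hausdorff measure}, Proc. Amer. Math. Soc. 121 (1994).
\bibitem{Ko} S. Ko{\l}odziej, \emph{The complex Monge-Amp\`ere equation}, Acta Math. 180 (1998); \emph{H\"older continuity of solutions to the complex Monge-Amp\`ere equation with the right-hand side in $L^p$: the case of compact K\"ahler manifolds}, Math. Ann. 342 (2008).
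\bibitem{Li} Y. Li, \emph{On collapsing Calabi-Yau fibrations}, J. Differential Geom. 117 (2021).
\bibitem{LS} G. Liu, G. Sz\'ekelyhidi, \emph{Gromov-Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below}, arXiv:1804.08567.
\bibitem{Yao} C. Yao, \emph{Existence of weak conical K\"ahler-Einstein metrics along smooth hypersurfaces}, arXiv preprint, August 2013.
\end{thebibliography}

\end{document}
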